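# Long-range order and spontaneous magnetization in quantum Heisenberg models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the quantum Heisenberg ferromagnet and antiferromagnet on $\mathbb Z^d$, for every spin and every positive temperature. We prove that the long-range order of every periodic Gibbs state equals the spontaneous magnetization. For the antiferromagnet in $d\ge3$, it follows that the Koma–Tasaki inequality is an equality and that the Néel transition is continuous. For spin $\frac12$, the density of long loops is twice the spontaneous magnetization.

*Math. Subj. Class.: 82B10, 82B20, 82B26, 60K35.*

## 1. Introduction

The order of a magnet can be measured in two ways. The spontaneous magnetization $m^*$ is the response to an infinitesimal field. The long-range order $\sigma$ is the root mean square of one component of the magnetization per site, at zero field. For the quantum Heisenberg antiferromagnet, Koma and Tasaki [KT] proved in 1993 that $m^*\ge\sqrt3\,\sigma$, and they expected equality.

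We prove the equality at all positive temperatures. We also prove that $m^*$ is continuous in the temperature, so that it vanishes at the transition. Both results follow from a theorem which also covers the ferromagnet: phases whose magnetizations have different lengths never coexist.

Our approach has a parallel in the work of Ercolani, Jansen and Ueltschi [EJU] on Bose–Einstein condensation. They realize occupation numbers and cycles as two marginals of one measure, transfer properties from one marginal to the other, and show that the two resulting order parameters coincide. They also note that positive weights on occupation numbers may correspond to cycle weights of either sign.

Heisenberg models have the same two marginals. The independence used in [EJU] is lost, and the Lee–Yang property of the occupation numbers replaces it. We observe that this property survives when certain permutations receive a negative weight. A dilute gas of such defects imitates an interaction that penalizes the length of the magnetization. If two lengths could coexist, this interaction would produce a singularity at nonzero field, which the Lee–Yang property forbids.

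Section 2 contains the setting, the results and a discussion of earlier work. The two marginals are studied in Section 3, and the defects in Section 4, where the main theorem is proved. Section 5 treats the antiferromagnet and Section 6 the loops.

## 2. Heisenberg models and their order parameters

### 2.1. Setting

Fix $d\ge1$, $S\in\{\frac12,1,\frac32,\dots\}$ and $\beta\in(0,\infty)$. Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L$ even, and let $\vec S_x$ be the spin-$S$ operators. Put $\epsilon_x=1$ for the ferromagnet and $\epsilon_x=(-1)^{x_1+\dots+x_d}$ for the antiferromagnet. With $\vec N_x=\epsilon_x\vec S_x$, the Hamiltonian is
$$H=-2\sum_{\{x,y\}}\vec N_x\cdot\vec N_y ,$$
where the sum is over nearest neighbours. We write $\langle\cdot\rangle_L$ for its Gibbs state. The *spontaneous magnetization* $m^*=m^*(\beta)$ is the right derivative at $h=0$ of
$$\lim_{L\to\infty}\frac1{|\Lambda|}\log\operatorname{Tr}\exp\Big(-\beta H+h\sum_xN^3_x\Big).$$
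Let $\vec m_\Lambda$ be the average of $\vec N_x$ over $\Lambda$. For even $R$, let $\vec m_R$ be its average over $\{1,\dots,R\}^d$.

A *periodic Gibbs state* is an infinite-volume state that is invariant under $(k\mathbb Z)^d$ for some even $k$ and satisfies the variational principle. We use the following standard facts [Is, BR].

* Limit points of $\langle\cdot\rangle_L$ are Gibbs states of period 2. If $\beta_n\to\beta$, a limit of Gibbs states of period 2 at $\beta_n$ is a Gibbs state at $\beta$.
* A periodic Gibbs state is a mixture of ergodic Gibbs states with the same period. In an ergodic state $\omega$, the components of $\vec m_R$ converge in mean square to those of a constant vector $\vec m(\omega)$.

It follows that
$$q(\omega)=\lim_{R\to\infty}\omega(|\vec m_R|^2)$$
exists and is the average of $|\vec m|^2$ over the ergodic components of $\omega$.

For $S=\frac12$ we also consider the loop representation [To, AN, U]. Each edge carries a rate-one Poisson process of *links* on the time circle of length $\beta$. A trajectory moves in the time direction and crosses every link it meets. After crossing, it keeps its direction for the ferromagnet and reverses it for the antiferromagnet. The measure $\mathbb P_L$ is the Poisson measure weighted by $2^{\#\text{loops}}$. Let $|\gamma|$ be the vertical length of the loop $\gamma$ divided by $\beta$, and let $\gamma_0$ be the loop through the origin at time $0$.

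### 2.2. Results

**Theorem 2.1 (Gibbs states).** *For both models and all $d,S,\beta$, every periodic Gibbs state satisfies $q(\omega)=m^*(\beta)^2$. In particular, $|\vec m(\omega)|=m^*(\beta)$ when $\omega$ is ergodic.*

**Theorem 2.2 (Antiferromagnet).** *Consider the antiferromagnet with $d\ge3$ and any $S$.*

*(a) For every $\beta$, the distribution of $m^3_\Lambda$ in the state $\langle\cdot\rangle_L$ converges to the uniform distribution on $[-m^*,m^*]$. In particular, $\sigma^2=\lim_L\langle(m^3_\Lambda)^2\rangle_L$ exists and $m^*=\sqrt3\,\sigma$.*

*(b) The function $\beta\mapsto m^*(\beta)$ is continuous on $(0,\infty)$.*

In this case $m^*$ vanishes for small $\beta$ and is positive for large $\beta$ [DLS, KLS, KT]. Thus $\beta_{\rm c}=\inf\{\beta:m^*(\beta)>0\}$ is positive and finite, and (b) gives $m^*(\beta_{\rm c})=0$.

**Theorem 2.3 (Long loops).** *For both models with $S=\frac12$, and all $d$ and $\beta$,*
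$$\lim_{t\to\infty}\liminf_{L\to\infty}\mathbb P_L(|\gamma_0|>t)=\lim_{t\to\infty}\limsup_{L\to\infty}\mathbb P_L(|\gamma_0|>t)=2m^*(\beta).$$

### 2.3. Relationship with existing results

Lower bounds on $m^*$ in terms of long-range order are due to Griffiths [G1], to Dyson, Lieb and Simon [DLS], and to Koma and Tasaki [KT]. The upper bound in Theorem 2.3 goes back to Tóth [To]; see also [GUW].

For the Ising model, the converse bounds were obtained by Lebowitz [Le], Bodineau [Bo] and Raoufi [Ra]. Continuity at the critical point is due to Aizenman, Duminil-Copin and Sidoravicius [ADS]. The plane rotator was treated in [MMP], except at countably many temperatures. These works use correlation inequalities, whereas Griffiths' second inequality fails for quantum Heisenberg models [HS].

The uniform law of Theorem 2.2(a) is known for the ferromagnet on the complete graph [BFU]. Two recent preprints concern the ferromagnet on $\mathbb Z^d$ at sufficiently low temperature. The first establishes spontaneous magnetization for $d\ge3$ [O1]. The second establishes the uniform law with radius $m^*$ for $d=3$ [O2], and it is the closest earlier result that we know of. We use neither. Our results have no restriction on the temperature, and they include the antiferromagnet.

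We do not treat ground states or exclude latent heat. For the ferromagnet we do not obtain Theorem 2.2, whose proof needs an infrared bound.

## 3. Permutations and occupation numbers

### 3.1. Reduction to spin $\frac12$

From now on, the spins with $\epsilon_x=-1$ are rotated by the angle $\pi$ about the second axis. Then
$$\vec N_x=(S^1_x,\epsilon_xS^2_x,S^3_x),$$
and $H$ is invariant under all translations. By a *rotation* we mean the image of a global spin rotation under this change of basis.

Let $\mathcal G$ be the set of translation-invariant Gibbs states in the new basis. For a local self-adjoint operator $\Psi$ with translates $\Psi_x$, put
$$p(\Psi)=\lim_L\frac1{|\Lambda|}\log\operatorname{Tr}\exp\Big(-\beta H+\sum_x\Psi_x\Big).$$
Gibbs states are the tangent functionals of the pressure [Is], so
$$\lim_{\lambda\downarrow0}\frac{p(\lambda\Psi)-p(0)}\lambda=\max_{\omega\in\mathcal G}\omega(\Psi).\tag{3.1}$$
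In particular, $m^*=\max_{\mathcal G}\omega(S^3_0)$.

As in [G2, SF], we represent each spin by $2S$ spins $\frac12$, called *qubits*. They inherit the sign $\epsilon$ of their site. Let $P$ project onto the vectors that are symmetric in the qubits of each site. Its range is the original Hilbert space. For two distinct qubits put
$$X_{ab}=\tfrac12+2\vec N_a\cdot\vec N_b .$$
If $a$ and $b$ lie at distinct sites $x$ and $y$, then on the range of $P$ we have
$$PX_{ab}P=Y_{xy}:=\tfrac12+\tfrac1{2S^2}\vec N_x\cdot\vec N_y .\tag{3.2}$$

### 3.2. The two marginals

Label spin up and spin down by the occupation numbers $0$ and $1$. The generating polynomial of an operator $A$ on $n$ qubits is
$$F_A(z,z')=\sum_{\eta,\eta'\in\{0,1\}^n}\langle\eta|A|\eta'\rangle\,z^\eta z'^{\,\eta'}.$$
If $\epsilon_a=1$, call $\eta_a$ the *source* and $\eta'_a$ the *target* of the qubit $a$. If $\epsilon_a=-1$, exchange these names. Let $u_a$ and $v_a$ denote the variables of the source and of the target.

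For a permutation $\pi$, define an operator $\Delta_\pi$ as follows. Its matrix element is $1$ if the source of $a$ equals the target of $\pi(a)$ for all $a$, and $0$ otherwise. Then
$$\Delta_{\rm id}=1,\qquad\Delta_{(ab)}=X_{ab},\qquad\Delta_\pi^*=\Delta_{\pi^{-1}}.$$
A product of two such operators is another one, multiplied by a factor $2$ for each closed loop of indices. In particular, $X_{ab}^2$ equals $1$ or $2X_{ab}$. For every choice of signs, $X_{12}X_{23}$ and $X_{23}X_{12}$ are the operators of the two 3-cycles.

If $A=\sum_\pi w(\pi)\Delta_\pi$, then
$$F_A=\sum_\pi w(\pi)\prod_a(1+u_av_{\pi(a)}).\tag{3.3}$$
This formula describes a joint weight: one chooses $\pi$ with weight $w$, and gives each pair $(a,\pi(a))$ an independent occupation number. The polynomial $F_A$ generates the marginal on occupation numbers.

### 3.3. Lee–Yang operators

Call $A$ a *Lee–Yang operator* if $A=0$ or if $F_A$ has no zero in the open unit polydisc. The first lemma is Asano's contraction principle [As].

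**Lemma 3.1.** *Lee–Yang operators are closed under scalar multiples, limits, tensor products and products. Suppose that $A(h)$ is holomorphic, nonzero and Lee–Yang for $\operatorname{Re}h>0$. Then $\operatorname{Tr}A(h)$ vanishes either nowhere or everywhere on this half-plane.*

*Proof.* Scalar multiples and tensor products are clear, and limits are covered by Hurwitz's theorem.

Suppose that $a+bz+cz'+ezz'\ne0$ for $|z|,|z'|<1$. Setting $z=z'$ and considering the product of the roots gives $|e|\le|a|\ne0$. Hence $a+e\zeta\ne0$ for $|\zeta|<1$.

Apply this contraction to each qubit, and put $D_\zeta=\operatorname{diag}(1,\zeta)^{\otimes n}$. For nonzero Lee–Yang operators $A$ and $B$, we find that $AD_\zeta B$ is Lee–Yang and that $\operatorname{Tr}AD_\zeta\ne0$. Now let $\zeta\uparrow1$ and use Hurwitz's theorem. ∎

The next lemma does not require the weights of the permutations to be positive.

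**Lemma 3.2.** *Let $n\in\{2,3\}$, and let $w$ be real with $\sum_\pi w(\pi)=1$. Assume that the numbers $M_{ij}=\sum_{\pi:\pi(i)=j}w(\pi)$ are nonnegative. If $n=3$, assume also that the three numbers $\sqrt{M_{1j}M_{3j}}$ satisfy the triangle inequalities. Then $\sum_\pi w(\pi)\Delta_\pi$ is Lee–Yang.*

*Proof.* The matrix $M$ is doubly stochastic. We first find a unitary matrix $U$ with $|U_{ij}|^2=M_{ij}$. For $n=2$, take a rotation. For $n=3$ this is a known criterion [AP]. The triangle inequalities give phases that make the first and third rows orthogonal. Complete these rows to a unitary matrix; the column sums then determine the moduli in the second row.

Expanding (3.3), the coefficient of $\prod_{i\in I}u_i\prod_{j\in J}v_j$ is $\sum_{\pi(I)=J}w(\pi)$. For $|I|=|J|$ it equals $|\det U_{IJ}|^2$. This is clear when $|I|\in\{0,1,n\}$. When $|I|=n-1$, it holds because complementary minors of a unitary matrix have equal modulus. By the Cauchy–Binet formula, the polynomial (3.3) is therefore
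$$\det\big(1+\operatorname{diag}(u)\,U\operatorname{diag}(v)\,U^*\big).$$
In the polydisc the matrix added to $1$ has norm less than one, so the determinant does not vanish. ∎

The case $n=2$ shows that $e^{tX_{ab}}$ is Lee–Yang for $t\ge0$. So is $e^{hS^3_a}$ for $\operatorname{Re}h\ge0$. By Trotter's formula, the same is true of
$$\exp\Big(\sum J_{ab}X_{ab}+h\sum_aS^3_a\Big),\qquad J_{ab}\ge0,\quad\operatorname{Re}h\ge0.\tag{3.4}$$
The projection $P$ is Lee–Yang too. Indeed, it is the limit of $\exp(t\sum(X_{ab}-1))$ as $t\to\infty$, where the sum is over pairs at a common site. These facts are classical [As, SF]. The new ingredient is an operator containing a coupling of the opposite sign.

**Lemma 3.3.** *For all sufficiently small $\tau>0$, the following operator is Lee–Yang:*
$$G=e^{\tau X_{23}/2}\Big(1+\tau^{3/2}X_{12}-\tfrac18\tau^{5/2}X_{13}\Big)e^{\tau X_{23}/2}.$$

*Proof.* Put $g=\tau^{3/2}$. We have $e^{\tau X_{23}/2}=\alpha+\alpha'X_{23}$, with $\alpha=1+O(\tau^2)$ and $\alpha'=\frac\tau2+O(\tau^2)$. Hence
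$$G=e^{\tau X_{23}}+gX_{12}+\frac{g\tau}2(X_{12}X_{23}+X_{23}X_{12})-\frac{g\tau}8X_{13}+O(g\tau^2).$$
The remainder is a real combination of the $\Delta_\pi$ with coefficients of the indicated order. After normalizing the weights, we obtain as $\tau\to0$
$$M_{ii}\to1,\qquad M_{12},M_{21}\sim g,\qquad M_{23},M_{32}\sim\tau,\qquad M_{13},M_{31}\sim\tfrac38g\tau .$$
The three numbers of Lemma 3.2, divided by $\sqrt{g\tau}$, tend to $\sqrt{3/8}$, $1$ and $\sqrt{3/8}$. These satisfy the triangle inequalities strictly. ∎

## 4. Dilute defects

### 4.1. Penalizing the magnetization

Let $\mathcal F$ be the class of functions $f:(0,\infty)\to\mathbb R$ whose derivative extends holomorphically to $\operatorname{Re}h>0$, with $\operatorname{Re}f'\ge0$. This class is convex.

It is also closed in the following sense: if $f_n\in\mathcal F$ converge on a dense set to a continuous function $f$, then $f\in\mathcal F$. Indeed, the mean value theorem bounds $f_n'$ at some point of a fixed compact interval. Since $\operatorname{Re}f_n'\ge0$, the $f_n'$ are then locally bounded, and Montel's theorem applies.

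For a local self-adjoint operator $\Phi$, put
$$\Theta_\Phi(h)=\max_{\omega\in\mathcal G}\big[\omega(\Phi)+h\,\omega(S^3_0)\big].$$

**Proposition 4.1.** *If $\Phi=-\sum c_{xy}Y_{xy}$ is a finite sum with $c_{xy}\ge0$, then $\Theta_\Phi\in\mathcal F$.*

These couplings have the sign that (3.4) excludes. We deduce the main theorem before proving the proposition.

*Proof of Theorem 2.1.* Let $\omega$ be an ergodic Gibbs state. Rotate it so that $\vec m(\omega)$ points along the third axis, and average over translations. This gives an element of $\mathcal G$ in which $S_0^3$ has expectation $|\vec m(\omega)|$. Hence $|\vec m(\omega)|\le m^*$, and so $q\le m^{*2}$ for all periodic Gibbs states.

Averaging over translations does not change $q$. It therefore remains to prove that $q\ge m^{*2}$ on $\mathcal G$.

For $\omega\in\mathcal G$, the decomposition into ergodic states of period 2 gives
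$$\omega(|\vec m_R|^2)\ge q(\omega)\ge\omega(S^3_0)^2 .\tag{4.1}$$
Up to an additive constant, $\Phi_R=-|\vec m_R|^2$ has the form required in Proposition 4.1. By the first inequality in (4.1) and the definition of $q$, the functions $\Theta_{\Phi_R}$ converge to the Lipschitz function
$$\Theta(h)=\sup_{\omega\in\mathcal G}\big[h\,\omega(S^3_0)-q(\omega)\big].$$
Thus $\Theta\in\mathcal F$, and $\Theta$ is analytic on $(0,\infty)$.

A state with $\omega(S^3_0)=m^*$ shows that $\Theta(h)\ge hm^*-m^{*2}$. For $h\ge2m^*$, the second inequality in (4.1) gives
$$\Theta(h)\le\max_{m\le m^*}(hm-m^2)=hm^*-m^{*2}.$$
By analyticity, $\Theta(h)=hm^*-m^{*2}$ for all $h>0$. Letting $h\downarrow0$, we get $\inf_{\mathcal G}q=m^{*2}$. ∎

### 4.2. Defects

Below, $\tau_0<\min(1,\beta)$ is a sufficiently small number depending only on $d,S,\beta$. Constants $C$ depend only on these parameters.

A *defect* has a duration $\tau\in(0,\tau_0]$ and two qubits $2,3$ at neighbouring sites $y,z$. A defect of the second kind also has a qubit $1$ at an arbitrary third site $x$. To each defect we attach an operator $A$, an *effect* $B$ and an *error* $\delta$:

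| kind | $A$ | $B$ | $\delta$ |
|---|---|---|---|
| first | $e^{-\tau X_{23}}$ | $-\tau Y_{yz}$ | $\tau^2$ |
| second | $1+\tau^{3/2}X_{12}-\frac18\tau^{5/2}X_{13}$ | $\tau^{3/2}Y_{xy}-\frac18\tau^{5/2}Y_{xz}$ | $\tau^3$ |

In both cases $A$ is positive definite, and $G=e^{\tau X_{23}/2}Ae^{\tau X_{23}/2}$ is Lee–Yang. By (3.2), we have
$$\|A-1\|\le C\tau,\qquad\|B\|^2\le C\delta,\qquad\|PAP-e^B\|\le C\delta,\tag{4.2}$$
the last bound holding on the range of $P$.

**Lemma 4.2.** *For $x\ne z$ and $\varepsilon>0$, there are finitely many defects and weights $c_i>0$ such that*
$$\sum_ic_iB_i=-Y_{xz},\qquad\sum_ic_i\delta_i\le\varepsilon .$$

*Proof.* We use induction on the graph distance. If $x$ and $z$ are neighbours, take a defect of the first kind with $\tau\le\varepsilon$ and weight $1/\tau$.

Otherwise, let $y$ be a neighbour of $z$ that is closer to $x$. A defect of the second kind with weight $8\tau^{-5/2}$ contributes $8\tau^{-1}Y_{xy}-Y_{xz}$, with error $8\sqrt\tau$. Fix $\tau$ so that this error is at most $\varepsilon/2$. Then add $8\tau^{-1}$ times a representation of $-Y_{xy}$ with error at most $\varepsilon\tau/16$. ∎

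For $s\in\mathbb C$, let
$$K=K(s)=\sum X_{ab}+s\sum_aS^3_a ,$$
where the first sum is over pairs of qubits at neighbouring sites. This operator commutes with $P$. On the range of $P$, it equals $-H+s\sum_xS^3_x$ plus a constant.

Consider a family of defects indexed by $j$, and write $X_j$ for the operator $X_{23}$ of the $j$-th one. We call the family *separated* if the neighbourhoods of radius 3 of the defects are pairwise disjoint. Define $V(t)$ by $V(0)=1$ and
$$V'(t)=V(t)\Big(K-\sum_j\mathbf 1_{\{t<\tau_j/2\}}X_j\Big).$$
Each defect thus switches off one coupling for a short time. For $\operatorname{Re}s\ge0$, the operator $V=V(\tau_0/2)$ is a finite product of operators of the form (3.4).

Let $V^\dagger$ be the same product in the reverse order. It equals $V^*$ when $s$ is real. The partition function with defects is
$$Z(s)=\operatorname{Tr}\Big(Pe^{(\beta-\tau_0)K}\,V^\dagger\Big(\prod_jG_j\Big)V\Big).$$

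**Lemma 4.3.** *For a separated family, $\log Z\in\mathcal F$.*

*Proof.* The function $Z$ is entire of exponential type and positive on $\mathbb R$. It is even, since flipping all occupation numbers preserves $P$ and every $X_{ab}$. By Lemma 3.1, it has no zero with $\operatorname{Re}s>0$. Hadamard's theorem gives
$$Z(s)=Z(0)\prod_k(1+s^2/t_k^2)$$
with real $t_k$. Hence $\operatorname{Re}(Z'/Z)\ge0$ for $\operatorname{Re}s>0$. ∎

### 4.3. The effect of the defects

We need a standard commutator estimate [BR]. Say that an operator has *strength* $(k,J)$ if it is a sum of terms acting on at most $k$ sites each, and the norms of the terms acting on any given site add up to at most $J$.

If $D_1,\dots,D_n$ have this strength and $E$ acts on at most $k$ sites, then
$$\|[D_n,[\dots,[D_1,E]]]\|\le n!\,(2kJ)^n\|E\| .\tag{4.3}$$
This holds because each term acts on at most $ik$ sites before the $i$-th commutator is taken. Summing the double series, we obtain for $kJ\le\frac18$
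$$\|e^{D_1}e^{D_2}Ee^{-D_2}e^{-D_1}\|\le\sum_{n\ge0}(4kJ)^n\|E\|\le2\|E\| .\tag{4.4}$$
These bounds do not involve the range of the terms.

**Lemma 4.4.** *For a separated family and real $|s|\le1$,*
$$\Big|\log Z(s)-\log\operatorname{Tr}\big(e^{\beta K}e^{\sum_jB_j}\big)\Big|\le C\sum_j\delta_j ,$$
*where the trace is over the range of $P$.*

*Proof.* This is a multiplicative error bound for a symmetric product formula; compare [CST]. Put
$$r_j(t)=(\tfrac{\tau_j}2-t)_+,\qquad\Omega_j=[X_j,K],\qquad\Gamma(t)=\prod_je^{-r_jX_j}e^{r_j^2\Omega_j/2}.$$
Each $\Omega_j$ is anti-Hermitian, has norm at most $C$, and acts within distance one of its defect. Also $\Gamma(\tau_0/2)=1$.

The operator $\hat V(t)=\Gamma(0)^{-1}V(t)\Gamma(t)$ satisfies
$$\hat V^{-1}\hat V'=\Gamma^{-1}K\Gamma-\sum_jr_j\Omega_j=K+\sum_jE_j(t).$$
Here $E_j$ acts within distance two of the $j$-th defect. The terms of first order in $r_j$ cancel, so $\|E_j(t)\|\le Cr_j(t)^2$.

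Next, $\Gamma(0)^*(\prod_jG_j)\Gamma(0)=\prod_jA_j'$, where
$$A_j'=e^{-\tau_j^2\Omega_j/8}A_je^{\tau_j^2\Omega_j/8}.$$
By (4.2), $\|A_j'-A_j\|\le C\tau_j^3\le C\delta_j$. Put $D=\sum_j\log A_j'$ and
$$W(t)=e^{D/2}\hat V(t)e^{-tK}e^{-D/2}.$$
Then $W(0)=1$ and
$$W^{-1}W'=\sum_je^{D/2}e^{tK}E_j(t)e^{-tK}e^{-D/2}.$$
For $t\le\tau_0/2$, both $D/2$ and $tK$ have strength $(k,C\tau_0)$. Here $k$ depends only on $d$, and it also bounds the number of sites on which $E_j$ acts. Thus (4.4) applies when $\tau_0$ is small. By Gronwall's inequality, $W=W(\tau_0/2)$ satisfies $\|W^{\pm1}\|\le e^\eta$, with $\eta=C\sum_j\tau_j^3$.

By construction,
$$V^*\Big(\prod_jG_j\Big)V=e^{\tau_0K/2}e^{D/2}\,W^*W\,e^{D/2}e^{\tau_0K/2}.$$
Since $Pe^{(\beta-\tau_0)K}\ge0$, it follows that $\log Z$ is within $2\eta$ of $\log\operatorname{Tr}(e^{\beta K}Pe^DP)$.

On the range of $P$, the operator $Pe^DP$ is the tensor product of the compressions of the $A_j'$. By (4.2), the $j$-th factor lies between $e^{-C\delta_j}e^{B_j}$ and $e^{C\delta_j}e^{B_j}$. Tensor products preserve the order of positive operators, and the claim follows. ∎

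We also need to merge two exponentials under a trace.

**Lemma 4.5.** *For Hermitian matrices $A$ and $B$,*
$$0\le\log\operatorname{Tr}e^Ae^B-\log\operatorname{Tr}e^{A+B}\le\sum_{n\ge2}\frac{\|\operatorname{ad}_B^nA\|}{n!}.$$

*Proof.* The first bound is the Golden–Thompson inequality.

For the second, differentiate $e^{B/2}e^{(t+1/2)A}e^{tB}$. This shows that $e^{B/2}e^Ae^{B/2}$ is the time-ordered exponential of $Q(t)=e^{-tB}Ae^{tB}+B$ over $[-\frac12,\frac12]$. Approximate it by a product of $N$ factors $e^{Q(t_i)/N}$, and apply Hölder's inequality for Schatten norms. Uniformly in $t$, we have
$$\|e^{Q(t)/N}\|_N^N\to\operatorname{Tr}e^{(Q(t)+Q(t)^*)/2}.$$
Since $[A,B]$ is anti-Hermitian, the norm of $\frac12(Q+Q^*)-(A+B)$ is at most the stated sum. ∎

### 4.4. Averaging over the defects

*Proof of Proposition 4.1.* We may assume that $\Phi\ne0$, since $\Theta_0$ is linear. Fix $\varepsilon>0$. By Lemma 4.2, we can write $\Phi=\sum_ic_iB_i$ with $\sum_ic_i\delta_i\le\varepsilon$. Put $c=\sum_ic_i$, and choose $r$ so that these defects lie in $[-r+4,r-4]^d$.

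Let $\ell>4r$ be even, and let $L$ be a multiple of $\ell$. Divide $\Lambda$ into $n=|\Lambda|/\ell^d$ cubes of side $\ell$. Independently in each cube, choose the $i$-th defect with probability $c_i/c$. Translate it by a uniform point of the concentric cube of side $\ell-2r$. The resulting family is separated; we index it by the cubes $j$.

Put
$$\lambda=\frac1{c\,\ell^d},\qquad f_{\ell,L}(h)=\frac1{\lambda|\Lambda|}\,\mathbb E\log\frac{Z(\lambda h/\beta)}{\operatorname{Tr}Pe^{\beta K(0)}} .$$
By Lemma 4.3, $f_{\ell,L}\in\mathcal F$. Moreover,
$$\mathbb E\sum_j\delta_j\le n\varepsilon/c=\varepsilon\lambda|\Lambda| .\tag{4.5}$$

Fix $h>0$, and take $\ell$ so large that $s=\lambda h/\beta\le1$. By Lemma 4.4, replacing $Z$ by $\operatorname{Tr}(e^{\beta K}\prod_je^{B_j})$ changes $f_{\ell,L}(h)$ by at most $C\varepsilon$.

We now replace the factors $e^{B_j}$ by their expectations, one at a time. With the other factors fixed, the trace is a positive linear functional of the factor in the $j$-th cube. Normalize it to a state $\varphi$. The variable $\xi=\log\varphi(e^{B_j})$ satisfies $|\xi|\le\|B_j\|$. Averaging over the $j$-th defect, we get
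$$0\le\log\mathbb Ee^\xi-\mathbb E\xi\le C\,\mathbb E\|B_j\|^2 .$$
Also, $\mathbb Ee^{B_j}$ lies between the two operators $\exp(\pm C\,\mathbb E\|B_j\|^2)\,e^{\mathbb EB_j}$. Put $\bar B=\sum_j\mathbb EB_j$. By (4.2) and (4.5),
$$\Big|f_{\ell,L}(h)-\frac1{\lambda|\Lambda|}\log\frac{\operatorname{Tr}e^{\beta K(s)}e^{\bar B}}{\operatorname{Tr}e^{\beta K(0)}}\Big|\le C\varepsilon ,\tag{4.6}$$
where both traces are over the range of $P$.

Let $C'$ denote constants that may depend on the chosen defects and weights, but not on $\ell$ or $L$. The operator $\bar B$ has strength $(3,C'\lambda)$, and
$$\Big\|\bar B-\lambda\sum_{x\in\Lambda}\Phi_x\Big\|\le C'\lambda|\Lambda|/\ell .$$
By Lemma 4.5 and (4.3), merging the two exponentials in (4.6) changes the logarithm by at most $C'\lambda^2|\Lambda|$ when $\ell$ is large. Therefore
$$\limsup_{L\to\infty}\Big|f_{\ell,L}(h)-\frac{p(\lambda\Phi+\lambda hS^3_0)-p(0)}\lambda\Big|\le C\varepsilon+C'(\lambda+\ell^{-1}).$$
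By (3.1), the quotient tends to $\Theta_\Phi(h)$ as $\ell\to\infty$.

Finally, let $\varepsilon\to0$. A diagonal choice gives a sequence in $\mathcal F$ that converges to $\Theta_\Phi$ at all positive rationals. Since $\Theta_\Phi$ is continuous, it belongs to $\mathcal F$. ∎

## 5. The antiferromagnet

We first record a consequence of Theorem 2.1 that holds for both models. Let $\mathsf U$ be uniform on $[-m^*,m^*]$. For an integer $k\ge0$, put
$$D_{R,k}=\int(\vec n\cdot\vec m_R)^k\,d\vec n-\mathbb E\,\mathsf U^k ,$$
where $\vec n$ is uniform on the unit sphere.

**Lemma 5.1.** *Every periodic Gibbs state satisfies $\omega(D_{R,k}^2)\to0$ as $R\to\infty$. If $\omega$ is invariant under rotations, then $\omega((m^3_R)^k)\to\mathbb E\,\mathsf U^k$.*

*Proof.* In an ergodic component, $(\vec n\cdot\vec m_R)^k$ converges in mean square to $(\vec n\cdot\vec m)^k$. By Theorem 2.1 we have $|\vec m|=m^*$, so $\vec n\cdot\vec m$ has the law of $\mathsf U$. Bounded convergence gives the first claim, which implies the second. ∎

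The only further input is the infrared bound of Dyson, Lieb and Simon [DLS]; see also [BU, Section 4]. It states that, for the antiferromagnet with $L$ even and every nonzero $\xi\in\frac{2\pi}L\Lambda$,
$$\hat G_L(\xi):=\sum_xe^{-i\xi\cdot x}\langle N^3_0N^3_x\rangle_L\le\frac{C_{d,S}\,(1+\beta^{-1})}{\sum_i(1-\cos\xi_i)} .\tag{5.1}$$
The use of such a bound to obtain continuity follows [ADS].

*Proof of Theorem 2.2.* Let $\chi_R(\xi)$ be the average of $e^{i\xi\cdot x}$ over $\{1,\dots,R\}^d$. By translation invariance,
$$\langle(m^3_R)^2\rangle_L-\langle(m^3_\Lambda)^2\rangle_L=\langle(m^3_R-m^3_\Lambda)^2\rangle_L=\frac1{|\Lambda|}\sum_{\xi\ne0}|\chi_R(\xi)|^2\hat G_L(\xi).\tag{5.2}$$
The right side of (5.1) is integrable for $d\ge3$, and $\chi_R\to0$ almost everywhere. Hence the upper limit of (5.2) as $L\to\infty$ is at most $(1+\beta^{-1})\kappa_R$, where $\kappa_R\to0$ and $\kappa_R$ does not depend on $\beta$.

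(a) Take any subsequence along which $\langle\cdot\rangle_L$ converges to a state $\omega$. The operators $m^3_R$ and $m^3_\Lambda$ commute and are bounded by $S$. By (5.2), their $k$-th moments agree in the limit $L\to\infty$ followed by $R\to\infty$. Lemma 5.1 gives $\langle(m^3_\Lambda)^k\rangle_L\to\mathbb E\,\mathsf U^k$. This limit does not depend on the subsequence.

(b) Let $\beta_n\to\beta$, and let $\omega_n$ be a limit of torus states at $\beta_n$. By (a) and (5.2),
$$0\le\omega_n\big((m^3_R)^2\big)-\tfrac13m^*(\beta_n)^2\le(1+\beta_n^{-1})\kappa_R .$$
Pass to any subsequence along which $m^*(\beta_n)\to a$ and $\omega_n\to\omega$. Then $\omega$ is a rotation-invariant periodic Gibbs state at $\beta$. Letting $n\to\infty$ and then $R\to\infty$, we get $\frac13a^2=\lim_R\omega((m^3_R)^2)$. By Lemma 5.1, this limit is $\frac13m^*(\beta)^2$. ∎

## 6. Long loops

We now take $S=\frac12$ and transfer Theorem 2.1 from the spins to the loops. Give each loop an independent uniform spin $\pm\frac12$. Let $\varsigma_x$ be the spin at $(x,0)$, and let $\bar\varsigma_R$ be its average over $\{1,\dots,R\}^d$. We write $K=K(0)$.

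Let $\mathcal E$ be a finite set of edges and let $f:\mathcal E\times[0,\beta]\to[-1,0]$ be measurable. Let $\Pi_f$ be the product of $1+f(e,t)$ over the links $(e,t)$ on $\mathcal E$. Let $U_f$ be the time-ordered exponential of $K+\sum_ef(e,t)X_e$ over $[0,\beta]$. Expanding $U_f$ in the links, as in [U], gives
$$\mathbb E_L\big[\Pi_f\,\bar\varsigma_R^{\,k}\big]=\frac{\operatorname{Tr}(m^3_R)^kU_f}{\operatorname{Tr}e^{\beta K}} .\tag{6.1}$$

**Lemma 6.1.** *Let $\mathcal A$ be an event that depends on the links of finitely many edges, and let $\phi$ be continuous. Along any sequence for which $\langle\cdot\rangle_L$ converges,*
$$\lim_{R\to\infty}\limsup_{L\to\infty}\big|\mathbb E_L[\mathbf 1_{\mathcal A}\,\phi(\bar\varsigma_R)]-\mathbb P_L(\mathcal A)\,\mathbb E\phi(\mathsf U)\big|=0 .$$

*Proof.* It is enough to treat $\phi(t)=t^k$. Suppose that $\mathcal A$ depends on the links of $\mathcal E$, and let $N$ be their number. Adding a link changes the number of loops by at most one. The law of these links therefore has density at most $C_{\mathcal E}2^N$ with respect to the Poisson measure, uniformly in $L$.

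The functions $\Pi_f$ span a dense subspace of the $L^2$ space of the Poisson measure [LP, Chapter 18]. We may thus replace $\mathbf 1_{\mathcal A}$ by $\Pi_f$.

The operator $U_f$ commutes with rotations. By (6.1), the difference to be estimated is $\operatorname{Tr}(DU_f)/\operatorname{Tr}e^{\beta K}$, with $D=D_{R,k}$. Let $\rho$ be the Gibbs density matrix, and expand $U_f$ in powers of $f$. The term of order $n$ is an integral, against a measure of total variation at most $(\beta|\mathcal E|)^n/n!$, of traces
$$\operatorname{Tr}D\rho^{s_0}X_{e_1}\rho^{s_1}\cdots X_{e_n}\rho^{s_n},\qquad s_i>0,\quad\sum_is_i=1 .$$
Put $a=\min(s_0,\frac12)$. By Hölder's inequality and interpolation of Schatten norms, such a trace has modulus at most
$$2^n\|D\rho^a\|_{1/a}\le2^n\|D\|^{1-2a}\langle D^2\rangle_L^{\,a}.$$
Lemma 5.1 and dominated convergence complete the proof. ∎

*Proof of Theorem 2.3.* For the upper bound, the loop representation in a field gives
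$$\frac{\operatorname{Tr}e^{-\beta H+h\sum_xS_x^3}}{\operatorname{Tr}e^{-\beta H}}=\mathbb E_L\prod_\gamma\cosh\frac{h|\gamma|}2 .$$
By Jensen's inequality and invariance under space-time translations, the logarithm of the right side is at least
$$|\Lambda|\Big(\frac h2-\frac{\log2}t\Big)\mathbb P_L(|\gamma_0|>t).$$
Divide by $h|\Lambda|$, and let $L\to\infty$, then $t\to\infty$, then $h\downarrow0$. This gives the upper bound $2m^*$.

For the lower bound, assume that $m^*>0$. Let $\mathcal A_r$ be the event that $\gamma_0$ leaves $[-r,r]^d$; it depends on finitely many edges. Take any subsequence along which $\mathbb P_L(\mathcal A_r)\to\nu$ and $\langle\cdot\rangle_L\to\omega$. For $k\ge1$, we claim that
$$\lim_R\lim_L\mathbb E_L\big[\varsigma_0\,\bar\varsigma_R^{\,2k-1}\big]=\lim_R\omega\big((m^3_R)^{2k}\big)=\mathbb E\,\mathsf U^{2k}.\tag{6.2}$$
Indeed, by translation invariance we may replace $S^3_0$ by its average over $\{1,2\}^d$. The first equality then holds in each ergodic component of period 2. The second is Lemma 5.1.

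On the complement of $\mathcal A_r$, reversing the spin of $\gamma_0$ changes the sign of $\varsigma_0$ and changes $\bar\varsigma_R$ by $O(R^{-d})$. That event does not contribute to (6.2). Since $|\varsigma_0|=\frac12$, Lemma 6.1 gives
$$\mathbb E\,\mathsf U^{2k}\le\tfrac12\,\nu\,\mathbb E|\mathsf U|^{2k-1},\qquad\text{that is,}\qquad\nu\ge2m^*\frac{2k}{2k+1}.$$
Letting $k\to\infty$, we obtain $\liminf_L\mathbb P_L(\mathcal A_r)\ge2m^*$ for every $r$.

It remains to pass from diameters to lengths. Let $J(\gamma)$ be the number of jumps of $\gamma$. The mean number of links is $\beta\sum_e\langle X_e\rangle_L\le2d\beta|\Lambda|$, and each link accounts for two jumps. Hence
$$\mathbb E_L\frac{J(\gamma_0)}{|\gamma_0|}=\frac1{|\Lambda|}\mathbb E_L\sum_\gamma J(\gamma)\le4d\beta .$$
It follows that $\mathbb P_L(\mathcal A_r,\ |\gamma_0|\le t)\le4d\beta t/r$. Letting $r\to\infty$, we get $\liminf_L\mathbb P_L(|\gamma_0|>t)\ge2m^*$ for every $t$. ∎
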